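\documentclass[a4paper,oneside,12pt]{amsart}

\title{The mean dimension of the space of complex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37B02; Secondary 32A60, 32A36, 58J22}
\keywords{Mean dimension, divisor, Bergman function, $L^2$ index}

\usepackage{mathtools,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dbar}{\bar\partial}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
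\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
The complex hypersurfaces of $\C^n$ whose volume in every unit ball is at most $d$ times that of a hyperplane through the centre form a compact space, on which $\C^n$ acts by translation.
Gromov introduced this system in 1999 and showed that its mean dimension is finite.
We prove that, for every non-integral $d$, the mean dimension is exactly twice the largest $L^2$ index density of the associated line bundles.
We deduce that it is asymptotic to $2(d/\pi)^n$ as $d\to\infty$, and that it vanishes to order exactly $n$ at the threshold $d=1$.
The hypersurfaces may be singular or non-reduced, and no spectral gap is assumed.
The upper bound comes from Bergman functions at a finite length scale, and the lower bound from a Gaussian counting argument.
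\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper, we compute the mean dimension of the space of complex hypersurfaces of $\C^n$ with locally bounded volume.
Mean dimension is the number of real parameters per unit volume needed to describe a point of a dynamical system.
On a complex torus, the number of parameters of an ample divisor is essentially an index, given by the Riemann--Roch theorem.
On $\C^n$, both numbers are infinite, and we shall prove that their densities still agree.

Gromov~\cite{Gro} defined mean dimension in order to measure solution spaces of elliptic equations on non-compact manifolds.
Two of his principal examples are spaces of Lipschitz holomorphic maps and spaces of complex subvarieties with locally bounded volume.
For the latter, he proved finiteness and gave estimates in terms of the volume bound, with unspecified constants; see \cite[Section~0.6]{Gro}.
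For Lipschitz holomorphic curves in projective space, the exact value was found by Matsuo and Tsukamoto~\cite{MT,T1}.
For subvarieties of positive dimension, as far as we know, neither the value nor its leading coefficient for large volume bounds has been determined.
We solve this problem for hypersurfaces of $\C^n$.

Let us state the result precisely.
Fix $n\ge2$.
For an effective divisor $D$ in $\C^n$, let $\sigma_D$ be its volume measure, counted with multiplicity, and set
\[
\Theta_D(x,r):=\frac{(n-1)!}{(\pi r^2)^{n-1}}\,\sigma_D(B(x,r)).
\]
A hyperplane through $x$ has $\Theta_D(x,r)=1$.
The space
\[
\M_d:=\{D \mid \Theta_D(x,1)\le d \text{ for every } x\in\C^n\}
\]
is compact in the weak topology of currents and is invariant under translation.
If $\mu$ is an invariant probability measure on $\M_d$, then the average of the currents $[D]$ is a constant form
\[
\theta_\mu:=\int [D]\,d\mu(D)=\frac i2\sum_{j,k}\theta_{jk}\,dz_j\wedge d\bar z_k .
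\]
We write $\det\theta_\mu:=\det(\theta_{jk})$, which is the density of the Riemann--Roch form $\theta_\mu^n/n!$, and we set
\[
\rho(d):=\max\{\det\theta_\mu \mid \mu \text{ is an ergodic measure on } \M_d\}.
\]

\begin{maintheorem}[Theorem~\ref{theorem: main}]
If $d>0$ is not an integer, then
\[
\dim(\M_d:\C^n)=2\rho(d).
\]
Moreover, without any restriction to non-integral $d$, we have
\[
\dim(\M_d:\C^n)=2\Bigl(\frac d\pi\Bigr)^n\bigl(1+O(d^{-1/2})\bigr)
\]
as $d\to\infty$, and $\dim(\M_d:\C^n)\asymp(d-1)^n$ for $1\le d\le 3/2$.
\end{maintheorem}

For $d<1$, the space $\M_d$ contains only the zero divisor.
At an integer $d\ge2$, we obtain only that the mean dimension lies between the left limit of $2\rho$ and $2\rho(d)$.
Subvarieties of higher codimension are not treated here.

The formula has a simple explanation.
If $f$ defines $D$ and $s$ is a small bounded holomorphic section of $\mathcal O(D)$, then $f+s$ defines a nearby divisor.
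The $L^2$ index theorem shows that the square-integrable sections have complex dimension $\det\theta_\mu$ per unit volume.
Two difficulties separate this explanation from a proof.
First, $\mathcal O(D)$ is only semipositive.
The Dolbeault Laplacian need not have a spectral gap, and we have no decay estimate that would allow us to superpose square-integrable sections with bounded coefficients.
Secondly, near a non-reduced divisor, the usual distances between divisors depend only H\"older continuously on the defining functions.
A count of defining functions in such a distance loses a constant factor.

We remove the second difficulty by normalising $f$ with the solution $\psi$ of the nonlocal equation
\[
\psi=\tfrac12\,\chi*\log\bigl(\abs f^2+\kappa^2e^{2\psi}\bigr),
\]
where $\chi$ is a radial mollifier and $\kappa>0$ is small.
The function $\abs fe^{-\psi}$ depends only on $D$, determines $D$, and is Lipschitz in $f$.
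For the first difficulty, we show that the index density is approximated from above by Bergman functions of balls of a fixed finite radius.
A weighted trace inequality then determines a holomorphic section on a large cube, up to an exponentially small error, from the expected number of linear functionals.
This gives the upper bound.
For the lower bound, we show that the bounded sections occupy a set of not too small Gaussian measure, and we extract from this set a cube of almost full dimension.

Several of these steps have antecedents.
The upper bound uses the metric mean dimension of Lindenstrauss and Weiss~\cite{LW}, following Tsukamoto's work on Brody curves and on anti-self-dual connections~\cite{T1,T2}.
The use of a dilation to make room for deformations is also familiar from Brody curves~\cite{MT}.
In \cite{MT}, the deformation theory is carried out for non-degenerate curves, and degenerate curves are first modified by gluing.
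Adding components to a divisor may raise the local volume bound by a definite amount, so we deform degenerate divisors directly.
For recent work on Brody curves in other targets, see \cite{Brody}.
For algebraic actions, the equality of mean dimension with a von Neumann dimension is due to Li and Liang~\cite{LL}.

Our index computation is the heat-kernel argument in the setting of Atiyah, Connes and Roe~\cite{Ati,Con,Roe}, combined with the linear-growth vanishing argument of Jost--Zuo and Cao--Xavier~\cite{JZ,CX}.
Counting concentrated functions by the first two traces of a Toeplitz operator is Landau's method~\cite{Lan}, which Lindholm~\cite{Lin} applied to weighted spaces of entire functions.
Gaussian correlation estimates for intersections of slabs were used by Gluskin~\cite{Glu}, and the combinatorial lemma producing the cube comes from Mendelson and Vershynin~\cite{MV}.

Section~\ref{section: space} sets up the space of divisors and its metric.
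Section~\ref{section: index} identifies the mean Bergman function with the index density.
Sections~\ref{section: upper} and~\ref{section: lower} prove the upper and lower bounds.
Section~\ref{section: density} studies the function $\rho$, and Section~\ref{section: main} assembles the results.

\section{The space of divisors}\label{section: space}

In this section, we fix notation and collect the compactness properties of $\M_d$.
We then construct the metric used in the rest of the paper and recall the definition of mean dimension.

\subsection{Notation}

Set $dd^c:=(i/\pi)\partial\dbar$ and $\omega:=(i/2)\sum dz_j\wedge d\bar z_j$, and let $dV$ be the Lebesgue measure.
Balls are open, and $Q_R:=[-R/2,R/2]^{2n}$.
The letter $C$ denotes positive constants which may depend on $n$, on $d$, and on parameters already fixed, but never on the divisor or on $R$.

A \emph{divisor} is $D=\Div f$ for an entire function $f\not\equiv0$.
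Its current is $[D]=dd^c\log\abs f$, and $\sigma_D=[D]\wedge\omega^{n-1}/(n-1)!$.
We write $T_aD:=\Div f(\cdot+a)$.
By the Crofton formula, $\Theta_D(x,r)$ is the average, over the complex lines through $x$, of the number of zeros of $f$ on the line that lie in $B(x,r)$.
In particular, it is non-decreasing in $r$ and tends to the multiplicity of $D$ at $x$ as $r\to0$.
See \cite[Chapter~III]{Dem}.

Fix a smooth radial function $\chi\ge0$ supported in $B(0,1)$ with $\int\chi\,dV=1$.
We set
\[
\varphi_f:=\chi*\log\abs f,\qquad
\alpha_D:=dd^c\varphi_f=\chi*[D],\qquad
v_D:=\abs fe^{-\varphi_f}.
\]
By the mean value property, $\varphi_{fe^h}=\varphi_f+\re h$ for entire $h$.
Hence $v_D$ depends only on $D$.
By subharmonicity, $0\le v_D\le1$.
The form $\alpha_D$ is semipositive, and each of its derivatives is bounded uniformly for $D\in\M_d$.
For a holomorphic function $s$, we write
\[
\abs s_f:=\abs se^{-\varphi_f},\qquad \norm s_U^2:=\int_U\abs s_f^2\,dV,\qquad \norm s:=\norm s_{\C^n}.
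\]
Whenever we replace $f$ by $fe^h$, we also replace $s$ by $se^h$.

\subsection{Compactness}

\begin{lemma}\label{lemma: potential}
Let $\varphi$ be a smooth real function on $B(x,2R)$ with $\abs{dd^c\varphi}\le\Lambda$, where $\Lambda>0$.
There is a holomorphic polynomial $h$ such that
\[
\abs{\varphi-\re h}+R\abs{\nabla(\varphi-\re h)}\le C\Lambda R^2
\]
on $B(x,R)$, with $C$ depending only on $n$.
\end{lemma}
\begin{proof}
By scaling, we assume $x=0$ and $R=1$.
The radial homotopy formula gives a real $1$-form $\beta$ with $d\beta=dd^c\varphi$ and $\abs\beta\le C\Lambda$.
Then $\dbar\beta^{0,1}=0$, and H\"ormander's theorem~\cite{Hor} gives $g$ with $\dbar g=\beta^{0,1}$ and $\norm g_{L^2(B(0,2))}\le C\Lambda$.
The function $\varphi':=2\pi\im g$ satisfies $dd^c\varphi'=dd^c\varphi$.
Interior estimates for the Laplacian bound $\varphi'$ and $\nabla\varphi'$ by $C\Lambda$ on $B(0,1)$.
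Finally, $\varphi-\varphi'$ is the real part of a holomorphic function on $B(0,2)$, and we take for $h$ a Taylor polynomial of high degree.
\end{proof}

Let $D=\Div f\in\M_d$, and let $s$ be holomorphic on $B(x,1)$.
Lemma~\ref{lemma: potential} and the Cauchy estimates give
\begin{equation}\label{equation: mean value}
\abs s_f(x)+\abs[\big]{\nabla\abs s_f}(x)\le C\norm s_{B(x,1)},
\end{equation}
where the second term is understood as the local Lipschitz constant.

If entire functions $f_j$ converge locally uniformly to $f\not\equiv0$, then $\log\abs{f_j}\to\log\abs f$ in $L^1_{\mathrm{loc}}$.
Hence the divisors converge weakly, and $\varphi_{f_j}\to\varphi_f$ in $C^\infty_{\mathrm{loc}}$.
Since $n\ge2$, the volume measure of a divisor gives no mass to a sphere.
Thus the ratios $\Theta(x,r)$ converge as well.

\begin{lemma}\label{lemma: compactness}
Every sequence in $\M_d$ has a subsequence with defining functions converging locally uniformly to some $f\not\equiv0$.
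In particular, $\M_d$ is compact.
\end{lemma}
\begin{proof}
Let $D_j$ be the sequence.
For each $k\ge2$, Lemma~\ref{lemma: potential} gives defining functions $g_{j,k}$ with $\abs{\varphi_{g_{j,k}}}\le C_k$ on $B(0,k)$.
Then $\abs{g_{j,k}}\le e^{C_k}$ on $B(0,k)$ and $\sup_{B(0,1)}\abs{g_{j,k}}\ge e^{-C_k}$.
Along a diagonal subsequence, $g_{j,k}\to g_k\not\equiv0$ on $B(0,k)$ for every $k$.
The divisors of the $g_k$ are compatible, so they are defined by one entire function $f$.
Write $g_k=fe^{h_k}$, and let $h_{j,k}$ be the Taylor polynomial of $h_k$ of degree $j$.
Then $g_{j,k}e^{-h_{j,k}}\to f$ locally uniformly on $B(0,k)$.
It remains to let $k=k(j)$ tend to infinity slowly.
\end{proof}

\begin{corollary}\label{corollary: uniform}
The following statements hold uniformly for $D=\Div f\in\M_d$.
\begin{enumerate}
\item There is $c_0>0$ such that every unit ball contains a point $y$ with $v_D(y)\ge c_0$.
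\item For $d'>d$, there is $\epsilon\in(0,c_0)$ such that every entire $s$ with $\sup\abs s_f\le\epsilon$ satisfies $\Div(f+s)\in\M_{d'}$ and $\abs{\varphi_{f+s}-\varphi_f}\le1$.
\item There is $\kappa>0$ such that $q_D:=\log(1+\kappa^2e^2v_D^{-2})$ satisfies $\chi*q_D\le1/4$.
\end{enumerate}
\end{corollary}
\begin{proof}
By translation invariance, it suffices to check each assertion at the origin.
The first two follow by contradiction from Lemma~\ref{lemma: compactness}.
For the second, note that $f_j\to f$ and $\sup\abs{s_j}_{f_j}\to0$ imply $f_j+s_j\to f$.
For the third, write $q_D=\log(v_D^2+\kappa^2e^2)-\log v_D^2$.
This shows that $(\chi*q_D)(0)$ is continuous in $D$.
It decreases to zero as $\kappa\to0$, and Dini's theorem applies.
\end{proof}

\subsection{The regularised metric}

Fix $\kappa$ as in Corollary~\ref{corollary: uniform}, and set
\[
\Phi(a,t):=\tfrac12\log\bigl(\abs a^2+\kappa^2e^{2t}\bigr).
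\]
Elementary differentiation and the inequality $y/(1+y)\le\log(1+y)$ give
\begin{equation}\label{equation: Phi}
\begin{gathered}
\abs{\Phi(a,t)-\Phi(a',t)}\le\frac{\abs{a-a'}}{2\kappa e^t},\\
0\le\partial_t\Phi(f(z),t)\le q_D(z)\quad\text{for } t\le\varphi_f(z)+1 .
\end{gathered}
\end{equation}
We also have $0\le\Phi(f,t)-\log\abs f\le q_D/2$ for such $t$.
Hence $\psi\mapsto\chi*\Phi(f,\psi)$ preserves the set of continuous functions with $0\le\psi-\varphi_f\le1$, and it is a contraction there in the uniform distance.
Let $\psi_f$ be its fixed point.
By uniqueness, $\psi_{fe^h}=\psi_f+\re h$.

\begin{definition}
For $D=\Div f\in\M_d$, we set $u_D:=\abs fe^{-\psi_f}$, a function with values in $[0,1]$.
We define
\[
\dist(D,D'):=\sup_{z\in\C^n}2^{-\abs z}\abs{u_D(z)-u_{D'}(z)}.
\]
\end{definition}

\begin{proposition}\label{proposition: Lipschitz}
Let $D=\Div f$ and $D'=\Div f'$ belong to $\M_d$.
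Suppose that $\abs{\varphi_f-\varphi_{f'}}\le\Lambda$ and $\abs{f-f'}_f\le\epsilon$ on $B(x,k)$.
Then
\[
\abs{u_D(x)-u_{D'}(x)}\le C_\Lambda(\epsilon+2^{-k}).
\]
\end{proposition}
\begin{proof}
Set $w:=\abs{\psi_f-\psi_{f'}}$, so that $w\le\Lambda+1$ on $B(x,k)$.
At a point of $B(x,k)$ where $\psi_f\ge\psi_{f'}$, we pass from $\Phi(f,\psi_f)$ to $\Phi(f',\psi_{f'})$ through $\Phi(f,\psi_{f'})$.
At the other points, we pass through $\Phi(f',\psi_f)$.
In both cases, \eqref{equation: Phi} gives
\[
\abs{\Phi(f,\psi_f)-\Phi(f',\psi_{f'})}\le(q_D+q_{D'})w+C_\Lambda\epsilon .
\]
Convolving with $\chi$, we obtain
\[
w(z)\le\tfrac12\sup_{B(z,1)}w+C_\Lambda\epsilon
\]
for $\abs{z-x}\le k-1$.
Iteration gives $w(x)\le C_\Lambda(\epsilon+2^{-k})$, and the assertion follows.
\end{proof}

By Lemma~\ref{lemma: compactness} and Proposition~\ref{proposition: Lipschitz}, the map $D\mapsto u_D$ is continuous for locally uniform convergence.
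It is injective, because $u_D=u_{D'}$ implies that $\log\abs{f/f'}$ is locally bounded.
Thus $\dist$ is a metric inducing the topology of $\M_d$.

\subsection{Mean dimension}

Let $X\subset\M_d$ be non-empty, closed and invariant.
Set $\dist_R(D,D'):=\sup_{a\in Q_R}\dist(T_aD,T_aD')$.
Let $\Widim_\epsilon(X,\dist_R)$ be the least $k$ such that $X$ has an open cover of multiplicity at most $k+1$ by sets of $\dist_R$-diameter less than $\epsilon$.
The \emph{mean dimension} is
\[
\dim(X:\C^n):=\lim_{\epsilon\to0}\lim_{R\to\infty}\frac{\Widim_\epsilon(X,\dist_R)}{R^{2n}}.
\]
It does not depend on the choice of a compatible metric.

We use the following theorem of Lindenstrauss and Weiss~\cite{LW}; see also \cite{T1} for actions of vector groups.
If $S(\epsilon)$ is the exponential growth rate, per unit volume, of the number of sets of $\dist_R$-diameter at most $\epsilon$ needed to cover $X$, then
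\[
\dim(X:\C^n)\le\liminf_{\epsilon\to0}\frac{S(\epsilon)}{\log(1/\epsilon)}.
\]
Let $N(R,\epsilon)$ be the least number of sets covering $X$ such that $\sup_{Q_R}\abs{u_D-u_{D'}}\le\epsilon$ for $D,D'$ in the same set.
Tiling the $\log_2(1/\epsilon)$-neighbourhood of a large cube by translates of $Q_R$, we obtain $S(\epsilon)\le R^{-2n}\log N(R,\epsilon)$ for every $R$.
Therefore, if $\epsilon_R\to0$ as $R\to\infty$, then
\begin{equation}\label{equation: metric bound}
\dim(X:\C^n)\le\liminf_{R\to\infty}\frac{\log N(R,\epsilon_R)}{R^{2n}\log(1/\epsilon_R)}.
\end{equation}

\section{Bergman functions and the index}\label{section: index}

In this section, we express the density of square-integrable holomorphic sections in terms of $\theta_\mu$.
Throughout, $\mu$ is an invariant probability measure on $\M_d$, and $\E$ denotes integration with respect to $\mu$.

\subsection{Bergman functions at a finite scale}

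For $1\le\ell\le\infty$, set
\[
B_D^\ell(x):=\sup\bigl\{\abs s_f(x)^2 \bigm| s \text{ is holomorphic on } B(x,\ell),\ \norm s_{B(x,\ell)}\le1\bigr\},
\]
and write $B_D:=B_D^\infty$.
These functions depend only on $D$ and are uniformly bounded by \eqref{equation: mean value}.
Montel's theorem and Fatou's lemma, applied to extremal functions, show that $B_D^\ell$ decreases to $B_D$ as $\ell\to\infty$.
Together with Lemma~\ref{lemma: compactness}, they also show that $B_D^\ell(0)$ is upper semicontinuous in $D$.

\subsection{Stationary currents}

We call a Borel family of currents $S_D$ \emph{stationary} if it commutes with translations and has uniformly bounded mass on unit balls.
In this case $\E S_D$ is a constant form, so that
\begin{equation}\label{equation: Stokes}
\E\,dS_D=0,\qquad \E\,dd^cS_D=0 .
\end{equation}

\begin{lemma}\label{lemma: products}
If $\mu$ is ergodic, then $\E\alpha_D^n=\theta_\mu^n$ and $\E([D]\wedge\alpha_D)=\theta_\mu^2$.
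\end{lemma}
\begin{proof}
Set $\chi_r(z):=r^{-2n}\chi(z/r)$ and $\alpha_{D,r}:=\chi_r*\alpha_D$.
The function $g_D:=\chi_r*\varphi_f-\varphi_f$ depends only on $D$, and for fixed $r$ it is uniformly bounded by Lemma~\ref{lemma: potential}.
We have $\alpha_{D,r}=\alpha_D+dd^cg_D$.
By \eqref{equation: Stokes}, neither expectation changes if we replace $\alpha_D$ by $\alpha_{D,r}$.
As $r\to\infty$, the mean ergodic theorem gives $\alpha_{D,r}(0)\to\theta_\mu$ in $L^2(\mu)$.
Since $\abs{\alpha_{D,r}}\le C$ and $\abs{\nabla\alpha_{D,r}}\le C/r$, we can pass to the limit in both expectations.
\end{proof}

\subsection{The index density}

Equip the trivial line bundle with the metric $e^{-2\varphi_f}$, whose Chern form is $\alpha_D$.
Let $\mathcal D:=\dbar+\dbar^*$ be the associated Dirac operator on $(0,*)$-forms.

\begin{lemma}\label{lemma: vanishing}
For $p\ge1$, every square-integrable harmonic $(0,p)$-form is zero.
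\end{lemma}
\begin{proof}
Let $\beta=\sum\beta_J\,d\bar z_J$ be such a form.
Since $\C^n$ is complete and $\alpha_D\ge0$, the Bochner--Kodaira--H\"ormander identity~\cite[Section~4.2]{Hor} shows that every $\beta_J$ is holomorphic.
Let $\beta'$ be $1/p$ times the contraction of $\beta$ with $\sum\bar z_j\,\partial/\partial\bar z_j$.
Then $\dbar\beta'=\beta$ and $\abs{\beta'}\le C\abs z\abs\beta$.
Choose a cut-off function $\zeta_R$ equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$, with $\abs{d\zeta_R}\le C/R$.
Since $\dbar^*\beta=0$, we have
\[
\abs{\langle\zeta_R\beta,\beta\rangle}=\abs{\langle\dbar\zeta_R\wedge\beta',\beta\rangle}\le C\norm\beta^2_{\C^n\setminus B(0,R)} .
\]
Letting $R\to\infty$ gives $\beta=0$.
\end{proof}

\begin{theorem}\label{theorem: index}
We have $\E B_D(0)\,dV=\E\alpha_D^n/n!$.
If $\mu$ is ergodic, then $\E B_D(0)=\det\theta_\mu$.
\end{theorem}
\begin{proof}
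Let $k_D(t,x)$ be the pointwise supertrace of the kernel of $e^{-t\mathcal D^2}$ on the diagonal.
It is independent of the choice of $f$.
The line bundles have uniformly bounded geometry.
Hence the heat kernels and their covariant derivatives are uniformly bounded for $t$ in compact subsets of $(0,\infty)$, and the local index theorem gives
\[
k_D(t,\cdot)\,dV\longrightarrow\alpha_D^n/n!
\]
uniformly as $t\to0$; see \cite{Roe}.
By finite propagation speed, the kernels vary continuously when the weights converge in $C^\infty_{\mathrm{loc}}$.

The derivative $\partial_te^{-t\mathcal D^2}$ is $-1/2$ times the supercommutator of $\mathcal D$ and $\mathcal De^{-t\mathcal D^2}$.
Thus $\partial_tk_D$ is a constant multiple of the divergence of the vector field whose components are the supertraces of Clifford multiplication composed with the diagonal kernel of $\mathcal De^{-t\mathcal D^2}$.
This vector field is stationary.
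By \eqref{equation: Stokes}, $\E k_D(t,0)$ is independent of $t$.

As $t\to\infty$, the diagonal trace in each degree decreases to that of the harmonic projection.
This limit is $B_D$ in degree zero, and it vanishes in the other degrees by Lemma~\ref{lemma: vanishing}.
The first assertion follows by dominated convergence, and the second by Lemma~\ref{lemma: products}.
\end{proof}

In particular, $\mu\mapsto\E B_D(0)$ is a continuous affine function of $\mu$.
For a non-empty closed invariant set $X\subset\M_d$, it attains its maximum over the invariant measures on $X$ at an ergodic measure.
We denote this maximum by $\rho(X)$.
By Theorem~\ref{theorem: index}, $\rho(\M_d)=\rho(d)$.

\section{The upper bound}\label{section: upper}

In this section, we prove the following theorem.

\begin{theorem}\label{theorem: upper}
Every non-empty closed invariant set $X\subset\M_d$ satisfies $\dim(X:\C^n)\le2\rho(X)$.
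\end{theorem}

We first count the sections of one line bundle on a large cube.
We then show that a negligible number of line bundles suffices for all of $X$.

\subsection{The linear estimate}

\begin{proposition}\label{proposition: linear}
For every $\eta>0$, there are $\gamma\in(0,\log2)$ and $C>0$ with the following property.
Let $R$ be sufficiently large, let $D=\Div f\in X$, and let $H$ be the Hilbert space of holomorphic functions on the interior of $Q_R$ with the norm $\norm\cdot_{Q_R}$.
Then $H$ has a closed subspace $E$ of complex codimension at most $(\rho(X)+\eta)R^{2n}$ such that
\[
\norm s_{Q_{R-2k}}\le Ce^{-\gamma k}\norm s_{Q_R}
\]
for $s\in E$ and $0<k<R/2$.
\end{proposition}
\begin{proof}
Let $\mu_\ell$ be an invariant measure on $X$ maximising the mean of the upper semicontinuous function $B_D^\ell(0)$, and let $\rho_\ell$ be the maximum.
If $\mu$ is a weak limit point of $\mu_\ell$ as $\ell\to\infty$, then $\lim\rho_\ell\le\int B_D^{\ell'}(0)\,d\mu$ for every finite $\ell'$.
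Hence $\lim\rho_\ell\le\rho(X)$.
Fix $\ell$ with $\rho_\ell<\rho(X)+\eta/2$.
Every weak limit of orbit averages over growing cubes is invariant.
By upper semicontinuity again, we have
\[
\int_{Q_R}B_D^\ell\,dV\le(\rho(X)+\eta/2)R^{2n}
\]
for all $D\in X$ and all large $R$.
Choose $\gamma,\tau>0$ so small that
\[
e^{2\gamma\ell}(1-\tau)^{-1}(\rho(X)+\eta/2)\le\rho(X)+\eta .
\]

Let $b(x)$ be the distance from $x\in Q_R$ to $\partial Q_R$, and set $W:=e^{\gamma b}$ and $Q':=Q_{R-2\ell}$.
Give $H$ the equivalent norm $\norm{Ws}_{Q_R}$.
For $x\in Q'$, we have
\[
W(x)^2\abs s_f(x)^2\le e^{2\gamma\ell}B_D^\ell(x)\norm{Ws}_{Q_R}^2 .
\]
Hence the Hermitian form $\norm{Ws}_{Q'}^2$ has trace at most $e^{2\gamma\ell}\int_{Q_R}B_D^\ell\,dV$ with respect to this norm.
It therefore has at most $(\rho(X)+\eta)R^{2n}$ eigenvalues greater than $1-\tau$.
Let $E$ be the orthogonal complement of the corresponding eigenvectors.
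For $s\in E$, we have
\[
\tau\norm{Ws}_{Q_R}^2\le\norm{Ws}_{Q_R\setminus Q'}^2\le e^{2\gamma\ell}\norm s_{Q_R}^2 .
\]
Since $W\ge e^{\gamma k}$ on $Q_{R-2k}$, the assertion follows.
\end{proof}

\subsection{Counting divisors}

\begin{proof}[Proof of Theorem~\ref{theorem: upper}]
Fix $\eta>0$, and take $\gamma$ from Proposition~\ref{proposition: linear}.
Let $R$ be large, and set $k:=\sqrt R$ and $Q:=Q_{R+4k}$.
Then $Q\subset B(0,nR)$.

We first group the divisors according to their curvature forms.
On each unit cube, the forms $\alpha_D$ lie in a fixed bounded subset of $C^{16n}$.
Such a set is covered by $\exp(C\delta^{-1/8})$ sets of uniform diameter at most $\delta$; see \cite{KT}.
Taking $\delta=R^{-2}$, we partition $X$ into at most
\[
\exp(CR^{2n+1/4})
\]
classes, in each of which the forms $\alpha_D$ differ by at most $R^{-2}$ on $B(0,2nR)$.

Fix one class and a member $\Div f_0$ of it.
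All norms below are taken with the weight $\varphi_{f_0}$.
By Lemma~\ref{lemma: potential}, each member of the class has a defining function $f$ with $\abs{\varphi_f-\varphi_{f_0}}\le C$ on $Q$.
Since $\abs f\le e^{\varphi_f}$, we have $\norm f_Q\le CR^n$.

Apply Proposition~\ref{proposition: linear} to $f_0$ and $Q$.
The orthogonal complement $E^\perp$ for the norm $\norm\cdot_Q$ has complex dimension $m\le(\rho(X)+\eta)(R+4k)^{2n}$.
We subdivide the class into at most $(CR^ne^{\gamma k})^{2m}$ parts, in each of which the projections of the functions $f$ to $E^\perp$ differ by at most $e^{-\gamma k}$.
If $f$ and $f'$ belong to the same part, then decomposing $f-f'$ along $E\oplus E^\perp$ gives
\[
\norm{f-f'}_{Q_{R+2k}}\le CR^ne^{-\gamma k}.
\]
By \eqref{equation: mean value}, the same bound holds pointwise on $B(x,k-1)$ for every $x\in Q_R$.
Since $\gamma<\log2$, Proposition~\ref{proposition: Lipschitz} yields
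\[
\sup_{Q_R}\abs{u_{\Div f}-u_{\Div f'}}\le CR^ne^{-\gamma k}=:\epsilon_R .
\]
Therefore
\[
\log N(R,\epsilon_R)\le CR^{2n+1/4}+2(\rho(X)+\eta)(R+4k)^{2n}(\gamma k+C\log R).
\]
As $\log(1/\epsilon_R)\sim\gamma\sqrt R$, inequality~\eqref{equation: metric bound} gives $\dim(X:\C^n)\le2(\rho(X)+\eta)$.
We conclude by letting $\eta\to0$.
\end{proof}

\section{The lower bound}\label{section: lower}

In this section, we turn square-integrable sections into cubes of divisors.

\begin{theorem}\label{theorem: lower}
If $0<d<d'$, then $\dim(\M_{d'}:\C^n)\ge2\rho(d)$.
\end{theorem}

We fix $c_0$ and $\epsilon$ as in Corollary~\ref{corollary: uniform}, so that $\epsilon<c_0\le1$.
Here $\dist$ denotes the metric of $\M_{d'}$.

\subsection{Concentrated sections}

\begin{lemma}\label{lemma: concentrated}
Let $\eta>0$.
For every large $R$, there are $D=\Div f\in\M_d$ and a finite-dimensional complex space of square-integrable entire functions, of dimension at least $(\rho(d)-\eta)R^{2n}$, on which $\norm s_{Q_R}^2\ge\norm s^2/2$.
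\end{lemma}
\begin{proof}
Let $T$ be the operator representing the form $\norm s_{Q_R}^2$ on the space of entire functions with $\norm s<\infty$.
Let $\abs{K(x,y)}$ be the pointwise norm of the reproducing kernel of this space.
Then $0\le T\le1$, and
\[
\tr T=\int_{Q_R}B_D\,dV,\qquad \tr T^2=\int_{Q_R}\int_{Q_R}\abs{K(x,y)}^2\,dV\,dV .
\]
Applying the definition of $B_D^\ell(x)$ to the reproducing kernel at $x$, we obtain
\[
\int_{B(x,\ell)}\abs{K(x,y)}^2\,dV(y)\ge\frac{B_D(x)^2}{B_D^\ell(x)}\ge2B_D(x)-B_D^\ell(x).
\]
The function $2t^2-t$ is non-positive on $[0,1/2]$ and at most $1$ on $[1/2,1]$.
Hence the number of eigenvalues of $T$ in $[1/2,1]$ is at least
\[
2\tr T^2-\tr T\ge\int_{Q_R}(3B_D-2B_D^\ell)\,dV-C\ell R^{2n-1}.
\]
Choose $\mu$ with $\E B_D(0)=\rho(d)$, and then $\ell$ with $\E B_D^\ell(0)\le\rho(d)+\eta/4$.
For large $R$, the mean of the right-hand side is at least $(\rho(d)-\eta)R^{2n}$.
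Some $D$ attains at least the mean.
\end{proof}

\subsection{Separation of divisors}

\begin{lemma}\label{lemma: separation}
For $L,\delta>0$, there is $\delta'>0$ with the following property.
Let $D=\Div f\in\M_d$, and let $s,s'$ be entire with $\sup\abs s_f\le\epsilon$ and $\sup\abs{s'}_f\le\epsilon$.
Suppose that
\[
\abs{s-s'}_f(x)\ge\delta,\qquad s(y)=s'(y)=0,\qquad v_D(y)\ge c_0
\]
for some $x,y$ with $\abs{x-y}\le L$.
Then
\[
\dist\bigl(T_x\Div(f+s),T_x\Div(f+s')\bigr)\ge\delta'.
\]
\end{lemma}
\begin{proof}
We may take $x=0$.
If no $\delta'$ exists, then Lemma~\ref{lemma: compactness} and Montel's theorem produce $f,s,s',y$ satisfying all the hypotheses with $\Div(f+s)=\Div(f+s')$.
Write $f+s=e^h(f+s')$.
By Corollary~\ref{corollary: uniform}, $\re h=\varphi_{f+s}-\varphi_{f+s'}$ is bounded, so $h$ is constant.
Evaluating at $y$ gives $e^h=1$.
Thus $s=s'$, contrary to the first hypothesis.
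\end{proof}

\subsection{A combinatorial lemma}

Let $A\subset\Z^M$, $J\subset\{1,\dots,M\}$, and $h\in\Z^J$.
We say that $A$ \emph{shatters} $(J,h)$ if, for every $I\subset J$, some $a\in A$ satisfies $a_j>h_j$ for $j\in I$ and $a_j\le h_j$ for $j\in J\setminus I$.
We include the short proof of the following lemma from \cite{MV}.

\begin{lemma}\label{lemma: shatter}
A non-empty finite set $A\subset\Z^M$ shatters at least $\abs A$ pairs.
\end{lemma}
\begin{proof}
A singleton shatters the pair with $J=\emptyset$.
Otherwise, choose $j$ and $b\in\Z$ such that $A_-:=\{a\in A\mid a_j\le b\}$ and $A_+:=A\setminus A_-$ are non-empty.
If $j\in J$, then a pair $(J,h)$ shattered by $A_-$ has $h_j<b$, and one shattered by $A_+$ has $h_j>b$.
Hence a pair shattered by both has $j\notin J$.
Adjoining $j$ with $h_j=b$ gives a pair shattered by $A$ but by neither $A_-$ nor $A_+$.
Thus the number of pairs for $A$ is at least the sum of the numbers for $A_-$ and $A_+$, and induction applies.
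\end{proof}

\subsection{Construction of cubes}

\begin{proof}[Proof of Theorem~\ref{theorem: lower}]
We may assume $\rho(d)>0$.
Fix $\eta\in(0,1)$ with $2\eta<\rho(d)$.
For large $R$, take $D=\Div f$ and the space given by Lemma~\ref{lemma: concentrated}.
By Corollary~\ref{corollary: uniform}, for a large $L$ independent of $R$, there is a set $Y$ of at most $\eta R^{2n}$ points with $v_D\ge c_0$ such that every point of $Q_R$ is within distance $L$ of $Y$.
Let $V$ be the subspace of functions vanishing on $Y$.
We regard $V$ as a real Euclidean space with the norm $\norm\cdot$.
Its real dimension satisfies
\[
m\ge2(\rho(d)-2\eta)R^{2n}.
\]
We shall find a cube in the convex set
\[
\mathcal K:=\{s\in V\mid \sup\abs s_f\le\epsilon\}.
\]

We first show that $\mathcal K$ is large.
Let $G$ be a standard Gaussian vector in $V$.
For each cube $P$ of the unit grid of $\C^n$, let $\tau_P$ be the expectation of $\sup_P\abs G_f^2$.
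The expectation of $\abs G_f(x)^2$ is at most $2B_D(x)$, and its integral over $\C^n$ is $m$.
By \eqref{equation: mean value}, we have $\tau_P\le C$ and $\sum_P\tau_P\le Cm$.
Fix $t>0$, independently of $R$, with $t^2\tau_P\le\epsilon^2/2$ for all $P$.
Markov's inequality gives
\[
\operatorname{Prob}\bigl(\sup\nolimits_P\abs{tG}_f\le\epsilon\bigr)\ge1-t^2\tau_P/\epsilon^2\ge\exp(-2t^2\tau_P/\epsilon^2).
\]
The Gaussian correlation inequality~\cite{Roy} states that the centred Gaussian measure of an intersection of closed symmetric convex sets is at least the product of their measures.
Therefore
\begin{equation}\label{equation: small ball}
\operatorname{Prob}(tG\in\mathcal K)\ge e^{-Cm}.
\end{equation}

We next choose coordinates.
Divide $Q_R$ into equal cubes of side $r\in[r_1/2,r_1]$, with centres $x_i$.
The gradient bound in \eqref{equation: mean value} gives
\[
\norm s_{Q_R}^2\le2r^{2n}\sum_i\abs s_f(x_i)^2+Cr^2\norm s^2 .
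\]
We fix $r_1\le1$ with $Cr_1^2\le1/4$.
Let $\xi_1,\dots,\xi_M$ be the real and imaginary parts of the functionals $s\mapsto s(x_i)e^{-\varphi_f(x_i)}$.
Since the elements of $V$ are concentrated on $Q_R$, we have
\[
\norm s^2\le C\sum_j\xi_j(s)^2\quad\text{for } s\in V,\qquad M\le Cm .
\]

For $\delta\in(0,1)$, define $a\colon\mathcal K\to\Z^M$ by $a_j(s):=\lfloor\xi_j(s)/\delta\rfloor$.
Each fibre of $a$ lies in a ball of radius $C\delta\sqrt m$, whose volume is at most $(C\delta)^m$.
The density of $tG$ is at most $(2\pi t^2)^{-m/2}$.
By \eqref{equation: small ball}, the map $a$ takes at least $(C\delta)^{-m}$ values, with $C$ independent of $\delta$ and $R$.
At least a fraction $2^{-M}$ of these values have the same reduction $p\in\{0,1\}^M$ modulo $2$.
Let $A$ be the set of the corresponding vectors $(a-p)/2$.

Let $(J,h)$ be a pair shattered by $A$ with $\abs J$ maximal.
Since $\abs{\xi_j}\le1$ on $\mathcal K$, each coordinate $h_j$ of a shattered pair has at most $3/\delta$ possible values.
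Lemma~\ref{lemma: shatter} gives
\[
2^{-M}(C\delta)^{-m}\le\abs A\le2^M(3/\delta)^{\abs J}.
\]
Since $M\le Cm$, we can fix $\delta$, independently of $R$, so that $\abs J\ge(1-\eta)m$.

Set $b_j:=\delta(2h_j+p_j+1)$ for $j\in J$.
For each $I\subset J$, shattering gives $s_I\in\mathcal K$ with $\xi_j(s_I)\ge b_j+\delta$ for $j\in I$ and $\xi_j(s_I)\le b_j$ for $j\in J\setminus I$.
For $w\in[0,1]^J$, set
\[
s_w:=\sum_{I\subset J}\Bigl(\prod_{j\in I}w_j\prod_{j\in J\setminus I}(1-w_j)\Bigr)s_I\in\mathcal K .
\]
By Corollary~\ref{corollary: uniform}, $w\mapsto\Div(f+s_w)$ is a continuous map into $\M_{d'}$.
We have $\xi_j(s_w)\le b_j$ on the face $w_j=0$ and $\xi_j(s_w)\ge b_j+\delta$ on the face $w_j=1$.
By Lemma~\ref{lemma: separation}, the images of opposite faces are at $\dist_R$-distance at least $\delta'$, where $\delta'$ is independent of $R$.
Lebesgue's covering lemma now gives
\[
\Widim_{\delta'}(\M_{d'},\dist_R)\ge\abs J\ge2(1-\eta)(\rho(d)-2\eta)R^{2n}.
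\]
We let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Dependence on the volume bound}\label{section: density}

In this section, we study the non-decreasing function $\rho$.
We prove its continuity away from the integers and determine its behaviour at both ends of its range.

\subsection{Continuity}

If $\lambda>0$, then dilating the divisors by $\lambda$ sends an ergodic measure to an ergodic measure and multiplies $\det\theta_\mu$ by $\lambda^{-2n}$.
We also have
\begin{equation}\label{equation: dilation}
\Theta_{\lambda D}(\lambda x,1)=\Theta_D(x,1/\lambda).
\end{equation}

\begin{proposition}\label{proposition: continuity}
The function $\rho$ is right-continuous, and it is continuous at every non-integral $d>0$.
\end{proposition}
\begin{proof}
If $d_j$ decreases to $d$, then any weak limit point of maximising measures on $\M_{d_j}$ is supported on $\M_d$.
Right-continuity follows from Theorem~\ref{theorem: index}.

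Let $d$ be non-integral and $\lambda>1$.
Set $d_\lambda:=\max_{D\in\M_d}\Theta_D(0,1/\lambda)$.
We claim that $d_\lambda<d$.
Otherwise, some $D=\Div f$ satisfies $\Theta_D(0,r)=d$ for $1/\lambda\le r\le1$.
Let $U\subset\mathbb P^{n-1}$ be the set of lines through the origin on which $f\not\equiv0$.
It is the complement of a proper algebraic subset, so it is connected and has full measure.
If $f$ had a zero with $1/\lambda<\abs z<1$ on a line of $U$, then it would have one on all nearby lines by Hurwitz's theorem.
The Crofton formula would then give $\Theta_D(0,1)>\Theta_D(0,1/\lambda)$.
Hence there is no such zero.
By Rouch\'e's theorem, for $1/\lambda<r<1$, the number of zeros in $B(0,r)$ is the same for all lines of $U$.
Thus $d=\Theta_D(0,r)$ is an integer, a contradiction.

By \eqref{equation: dilation}, dilation by $\lambda$ maps $\M_d$ into $\M_{d_\lambda}$.
Hence $\rho(d_\lambda)\ge\lambda^{-2n}\rho(d)$, and left-continuity follows as $\lambda\to1$.
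\end{proof}

\subsection{Large volume bounds}

\begin{proposition}\label{proposition: large}
There is $C$ depending only on $n$ such that
\[
(1-Cd^{-1/2})(d/\pi)^n\le\rho(d)\le(d/\pi)^n
\]
for every $d>0$.
\end{proposition}
\begin{proof}
For an invariant measure on $\M_d$, we have $\E\sigma_D=(\tr\theta_\mu)\,dV$.
The unit ball has volume $\pi^n/n!$.
Hence
\[
\frac\pi n\tr\theta_\mu=\E\Theta_D(0,1)\le d,
\]
and the inequality of arithmetic and geometric means gives the upper bound.

For the lower bound, let $D$ be the union of the hyperplanes $\{z_j=c\}$ with $1\le j\le n$ and $c\in a(\Z+i\Z)$, where $a>0$.
The invariant measure on its orbit is ergodic and has $\theta_\mu=a^{-2}\omega$.
Each period cube carries the mass $na^{2n-2}$.
Counting the period cubes that meet a unit ball, we obtain
\[
\Theta_D(x,1)\le\pi a^{-2}\bigl(1+a\sqrt{2n}\bigr)^{2n}.
\]
For large $d$, we thus have $D\in\M_d$ when $a^{-2}=(1-Cd^{-1/2})d/\pi$ with a suitable $C$.
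For bounded $d$, the lower bound is trivial after enlarging $C$.
\end{proof}

\subsection{The threshold}

\begin{proposition}\label{proposition: threshold}
There is $C$ depending only on $n$ such that
\[
C^{-1}\delta^n\le\rho(1+\delta)\le C\delta^n
\]
for $0\le\delta\le1/2$.
\end{proposition}
\begin{proof}
We begin with the lower bound.
Let $D$ be the lift of a smooth ample divisor on $\C^n/(\Z+i\Z)^n$.
Its mean form is positive definite.
For small $r$, each non-empty intersection $D\cap B(x,r)$ is a graph of slope $O(r)$ over a subset of a ball of radius $r$ in a hyperplane.
Hence $\Theta_D(x,r)\le1+Cr^2$.
By \eqref{equation: dilation}, we have $\lambda D\in\M_{1+C\lambda^{-2}}$ for large $\lambda$, and the lower bound follows.

We turn to the upper bound.
Every $D=\Div f\in\M_{3/2}$ has multiplicity one at each of its points.
Lemma~\ref{lemma: compactness} therefore gives
\begin{equation}\label{equation: smooth}
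C^{-1}\le\abs{\partial f}e^{-\varphi_f}\le C\quad\text{on } D .
\end{equation}
In suitable unitary coordinates centred at any of its points, $D$ consequently contains a holomorphic graph $z_n=g(w)$ over $\abs w\le r_0$, with $g(0)=0$, $dg(0)=0$ and $\abs{dg}\le1$.
Here $r_0\in(0,1/2)$ depends only on $n$.

Suppose now that $D\in\M_{1+\delta}$.
The monotonicity identity~\cite[Section~17]{Sim} gives
\[
\delta\ge\Theta_D(0,1)-1=\frac{(n-1)!}{\pi^{n-1}}\int_{B(0,1)}\frac{\abs{z^\perp}^2}{\abs z^{2n}}\,d\sigma_D
\ge C^{-1}\int_{\abs w\le r_0}\abs[\Big]{g-\sum_jw_j\partial_jg}^2,
\]
where $z^\perp$ is the component of $z$ normal to $D$.
The quadratic Taylor term of $g-\sum w_j\partial_jg$ is minus that of $g$.
The Cauchy estimates give $\abs{\nabla^2g(0)}^2\le C\delta$.
Thus the Gauss map $\mathcal G:=[\partial f]\colon D\to\mathbb P^{n-1}$ satisfies $\abs{d\mathcal G}^2\le C\delta$ everywhere.

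Let $\mu$ be an ergodic measure on $\M_{1+\delta}$.
After a unitary rotation, $\theta_\mu$ is diagonal with entries $\lambda_1\ge\dots\ge\lambda_n\ge0$.
With $\nu:=\partial f/\abs{\partial f}$, we have
\[
\E\bigl(\abs{\nu_j}^2\sigma_D\bigr)=\lambda_j\,dV .
\]
Let $\omega_{\mathrm{FS}}:=dd^c\log\abs\zeta$ be the Fubini--Study form.
Choose a smooth function $h$ on $\mathbb P^{n-1}$ such that $\omega':=\omega_{\mathrm{FS}}+dd^ch$ vanishes near $[1:0:\dots:0]$.
Then
\[
\abs{\mathcal G^*\omega'}\le C\delta(1-\abs{\nu_1}^2).
\]
On $D$, we have
\[
\mathcal G^*\omega'=\alpha_D+dd^c\bigl(\log\abs{\partial f}-\varphi_f+h\circ\mathcal G\bigr).
\]
The function in parentheses depends only on $D$ and is bounded by \eqref{equation: smooth}.
By \eqref{equation: Stokes} and Lemma~\ref{lemma: products}, we obtain $\E([D]\wedge\mathcal G^*\omega')=\theta_\mu^2$.
Taking the wedge product with $\omega^{n-2}$ gives
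\[
\lambda_1\lambda_2\le C\delta(\lambda_2+\dots+\lambda_n)\le C\delta\lambda_2 .
\]
Hence either $\lambda_2=0$ or $\lambda_1\le C\delta$.
In both cases, $\det\theta_\mu\le C\delta^n$.
\end{proof}

\section{Mean dimension of the space of divisors}\label{section: main}

We can now combine the two bounds with the properties of $\rho$.

\begin{theorem}\label{theorem: main}
Let $n\ge2$.
For every $d>0$, we have
\begin{equation}\label{equation: sandwich}
2\lim_{t\uparrow d}\rho(t)\le\dim(\M_d:\C^n)\le2\rho(d).
\end{equation}
Moreover, the following statements hold with $C$ depending only on $n$.
\begin{enumerate}
\item If $d$ is not an integer, then $\dim(\M_d:\C^n)=2\rho(d)$, and the mean dimension is continuous at $d$.
\item For every $d\ge1$, we have
\[
2(1-Cd^{-1/2})(d/\pi)^n\le\dim(\M_d:\C^n)\le2(d/\pi)^n .
\]
\item For $1\le d\le3/2$, we have
\[
C^{-1}(d-1)^n\le\dim(\M_d:\C^n)\le C(d-1)^n .
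\]
\end{enumerate}
\end{theorem}
\begin{proof}
Theorems~\ref{theorem: upper} and~\ref{theorem: lower} give \eqref{equation: sandwich}.
The first statement then follows from Proposition~\ref{proposition: continuity}.
The bounds for $\rho$ in Propositions~\ref{proposition: large} and~\ref{proposition: threshold} are continuous in $d$.
Hence they pass to the mean dimension through \eqref{equation: sandwich}, which proves the other two statements.
\end{proof}

\end{document}
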